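\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\def\CC{\mathbb{C}}\def\QQ{\mathbb{Q}}\def\ZZ{\mathbb{Z}}\def\BB{\mathbb{B}}
\def\E{\mathcal{E}}\def\Oc{\mathcal{O}}\def\M{\mathcal{M}}\def\D{\mathcal{D}}\def\Y{\mathcal{Y}}
\def\Mon{\mathbf{M}}\def\Bi{\mathbf{B}}\def\Sym{\mathfrak{S}}
\def\Fi{\mathrm{Fi}}\def\ssm{\smallsetminus}\def\eps{\varepsilon}
\def\la{\langle}\def\ra{\rangle}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\codim}{codim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
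\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\title[The monstrous proposal in positive characteristic]{Good reduction of the bimonster cover and the monstrous proposal in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Allcock's $13$-dimensional ball quotient is the complex fiber of a moduli space of abelian varieties that is smooth over $\ZZ[\omega,1/6]$. We prove that its bimonster cover, recently obtained over $\CC$ by Engel and Looijenga, exists over this ring and is \'etale away from the discriminant. In particular the cover has good reduction at all thirteen primes $p\ge5$ that divide the order of the Monster. We deduce the monstrous proposal in every characteristic other than $2$ and $3$, and attach to these abelian varieties canonical Galois representations in the bimonster with very little ramification. Our tool is a general criterion that tests the good reduction of a cover on boundary strata of dimension two.
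\end{abstract}
\maketitle

\section{Introduction}

The monstrous proposal \cite{A09a} relates the Monster group $\Mon$ to a quotient of the complex $13$-ball. That quotient is one fiber of an arithmetic moduli space, and our aim is to show that the Monster is present in the other fibers too.

Let $\E=\ZZ[\omega]$ be the ring of Eisenstein integers, and put $\theta=\omega-\bar\omega$ and $\Oc=\E[1/6]$. By an \emph{Eisenstein $14$-fold} over an $\Oc$-scheme we mean an abelian scheme $A$ of dimension $14$ with an action of $\E$ and a polarization $\lambda$ such that
\begin{itemize}
\item $\omega$ acts on the Lie algebra with eigenvalues $\omega$ and $\bar\omega$, of multiplicities $13$ and $1$;
\item the Rosati involution induces complex conjugation on $\E$, and $\ker\lambda=A[\theta]$.
\end{itemize}
Let $\M$ be their moduli stack, with the scalar automorphisms $\mu_6$ divided out. It is smooth over $\Oc$, and $\M_\CC$ is Allcock's ball quotient. Let $E$ be the elliptic curve $y^2=x^3+1$, with its principal polarization $\lambda_E$ and with $\omega$ acting as $\omega$ on its Lie algebra. A \emph{root} of $A$ is an $\E$-linear homomorphism $r:E\to A$ with $r^*\lambda=3\lambda_E$. The geometric points that have a root make up the \emph{discriminant} $\D\subset\M$, and we put $\M^\circ=\M\ssm\D$.

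A simple loop around the discriminant in the coarse space of $\M_\CC$ is called a \emph{meridian}. The proposal asserts that
\begin{equation}\label{eq:EL}
\pi_1^{\mathrm{orb}}(\M^\circ_\CC)\big/\la\!\la\text{squares of meridians}\ra\!\ra\;\cong\;\Bi:=(\Mon\times\Mon)\rtimes\ZZ/2,
\end{equation}
the \emph{bimonster}. It has just been proved by Engel and Looijenga \cite[Thm.~1.1]{EL}, building on work of Allcock--Basak \cite{AB} and Looijenga \cite{Loo}. We take \eqref{eq:EL} as our starting point and call the resulting $\Bi$-cover of $\M^\circ_\CC$ the \emph{bimonster cover}.

\begin{theorem}[Main theorem]\label{thm:main}\leavevmode
\begin{enumerate}
\item[(i)] The bimonster cover is the complex fiber of a unique finite \'etale $\Bi$-torsor $\Y\to\M^\circ$ over $\ZZ[\omega,1/6]$.
\item[(ii)] Let $k$ be an algebraically closed field of characteristic other than $2$ and $3$, with a homomorphism $\Oc\to k$. Then the monodromy of $\Y_k$ induces an isomorphism
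\[
\pi_1^{\mathrm{tame}}(\M^\circ_k)\big/\la\!\la\text{\rm squares of meridians}\ra\!\ra\;\cong\;\Bi .
\]
\end{enumerate}
\end{theorem}

Tameness and meridians in positive characteristic are defined in Subsection \ref{ss:tame}. No condition is imposed at the cusps.

The point of the theorem is the set of primes. Grothendieck's theory of specialization applies at primes that do not divide the order of the covering group, and so it misses
\[
5,\ 7,\ 11,\ 13,\ 17,\ 19,\ 23,\ 29,\ 31,\ 41,\ 47,\ 59,\ 71.
\]
The familiar covers that stay \'etale at primes dividing their degree do so because they parametrize markings, such as orderings of points on a line, labelings of the lines on a cubic surface, or level structures. Allcock suggested that the bimonster cover should also parametrize markings of some kind. No geometric description of these is known, and we do not give one. Theorem \ref{thm:main} shows that the cover nevertheless has the arithmetic of a level structure.

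To make this concrete, let $A$ be an Eisenstein $14$-fold over a field $F$, without roots over $\bar F$. The fiber of $\Y$ defines a homomorphism $\rho_A:\Gal_F\to\Bi$ from the absolute Galois group, canonical up to conjugacy.

\begin{corollary}\label{cor:galois}\leavevmode
\begin{enumerate}
\item[(i)] Suppose that $F$ is a number field and $v\nmid6$ is a finite place at which $A$ has good reduction. Then the image under $\rho_A$ of the inertia group at $v$ has order at most $2$. It is trivial if the reduction of $A$ has no root over the algebraic closure of the residue field.
\item[(ii)] For every prime $p\ge5$, every conjugacy class of $\Bi$ is the Frobenius class of some $A$ over a finite field of characteristic $p$.
\end{enumerate}
\end{corollary}

\begin{question}
Can $\rho_A$ be constructed directly from the geometry of $A$? How does the cover degenerate at $2$ and $3$?
\end{question}

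Our approach was suggested by the paper \cite{ABL} of Allcock, Basak and Looijenga. They use a Lefschetz argument to move the fundamental group of the moduli space of cubic surfaces to its boundary. For the $13$-ball quotient, Looijenga observed that such arguments reduce the fundamental group to a neighborhood of the mirror intersections of dimension three (see the introduction of \cite{Loo}), and a refined Lefschetz argument is the basis of \cite{EL}. All of this takes place over $\CC$. On the arithmetic side, Achter \cite{Ach} extended the ball quotient descriptions of several classical moduli spaces to mixed characteristic, and Raynaud \cite{Ray} and Obus \cite{Ob} gave criteria for the good reduction of three-point covers whose group has a cyclic Sylow $p$-subgroup. We know of no earlier result on the reduction of the bimonster cover.

The proof has two ingredients. The first is that a Lefschetz argument transports good reduction. If the boundary of every stratum of a normal crossing compactification supports an ample divisor, then a cover has good reduction as soon as its restrictions to the two-dimensional strata do. We apply this to a blowup of a hyperplane section that misses the cusps. Its two-dimensional strata lie over mirror intersections of codimension at least $10$.

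The second ingredient is a property of the Monster. The local monodromy group along an intersection of codimension at least $10$ commutes with no element of $\Bi$ of prime order $\ge5$. It follows that on the two-dimensional strata the bimonster cover has monodromy groups of order $2^a3^b$, to which Grothendieck's theorem does apply. There is no room to spare, since the property fails in codimension $9$.

Sections \ref{s:moduli} and \ref{s:local} supply the geometry and the group theory, and Section \ref{s:proof} combines them. The criterion for good reduction is proved in the Appendix, which uses nothing from the other sections.

\tableofcontents

\section{The moduli space and its mirrors}\label{s:moduli}

\subsection{Level structures}
There is a unique hermitian $\E$-lattice $L$ of signature $(13,1)$ with $L=\theta L^*$ \cite[\S1]{A09a}. Let $\BB$ be the ball of negative lines in $L\otimes_\E\CC$. The first homology group of a complex Eisenstein $14$-fold is a copy of $L$, its Hodge structure is a point of $\BB$, and its roots are the vectors of norm $3$ orthogonal to that point. Thus $\M_\CC=[\PU(L)\backslash\BB]$, and $\D_\CC$ is the image of the mirrors of the triflections in the vectors of norm $3$. These mirrors form one orbit, so all meridians are conjugate.

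Let $S$ be the moduli scheme of Eisenstein $14$-folds with an $\E$-linear isomorphism $A[3]\cong(\E/3)^{14}$. It is smooth and quasi-projective over $\Oc$, of relative dimension $13$ \cite{Lan}. The finite group $\Lambda=\GL_{14}(\E/3)/\mu_6$ acts on it, and $\M=[S/\Lambda]$. A superscript $\circ$ will always indicate that the preimage of $\D$ has been removed.

Fix a prime $p\ge5$ and a countable algebraically closed field $k$ of characteristic $p$, with a homomorphism $\Oc\to k$. Let $R$ be the ring of Witt vectors of $k$ and $K$ its fraction field. Dimensions of schemes over a discrete valuation ring are understood to be relative dimensions. Since $\M_\CC$ is connected, $\Lambda$ permutes the connected components of $S_R$ transitively. We fix one component and call it $X$.

By the theory of the minimal compactification \cite[Thm.~7.2.4.1]{Lan}, a power of the Hodge bundle embeds $X$ in a projective space over $R$ in such a way that its closure adds only a set finite over $R$, the \emph{cusps}. In particular $X_k$ is not empty. So $X$ has $R$-points and $X_K$ is geometrically connected.

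\subsection{Mirrors and flats}\label{ss:flats}
For a geometric point $x$ of $X$, the $\E$-module $\Hom_\E(E,A_x)$ carries the positive definite hermitian form
\[
\la r,s\ra=\lambda_E^{-1}s^\vee\lambda r\in\End_\E(E)=\E .
\]
The roots are its vectors of norm $3$. All inner products are divisible by $\theta$, because $\lambda r$ kills $E[\theta]$. By \cite[Thm.~3]{A09b}, a positive definite lattice with this divisibility that is spanned by roots is an orthogonal sum of copies of four lattices $L_1,L_2,L_3,L_4$. Here $L_i$ has rank $i$, and the determinants are $3,6,9,9$. Hence \emph{every sublattice spanned by roots has determinant prime to $p$}.

The pairs $(x,r)$, with $r$ a root of $A_x$, are parametrized by a scheme that is finite and unramified over $X$ (this is a special cycle in the sense of \cite[\S2]{KR}). On each of its connected components the restriction of $r$ to $E[3]$ is constant. Two roots with the same restriction are equal, since their difference has norm at most $12$, whereas a nonzero vector divisible by $3$ has norm at least $27$. So every component embeds in $X$ as a closed subscheme. We call these subschemes the \emph{mirrors} of $X$.

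\begin{lemma}\label{lem:flats}
Every scheme-theoretic intersection of mirrors is smooth over $R$. Its codimension at a point $x$ is the rank of the lattice spanned by the corresponding roots of $A_x$.
\end{lemma}
\begin{proof}
In characteristic zero this is clear from the ball. Let $x\in X(k)$, let $P$ be the lattice in question, and let $m$ be its rank. The homomorphism $P\otimes_\E E\to A_x$ pulls $\lambda$ back to a polarization of degree prime to $p$. It therefore embeds $P\otimes_\E E[p^\infty]$ in $A_x[p^\infty]$ as an orthogonal direct summand. The same holds on any deformation to which $P$ lifts. The complementary summand is a principally polarized $p$-divisible group with an $\E$-action of signature $(13-m,1)$.

By the Serre--Tate theorem, the completion of our intersection at $x$ is the deformation space of this complementary summand. By Grothendieck--Messing theory that space is formally smooth over $R$ of dimension $13-m$.
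\end{proof}

A \emph{flat} is a connected component of an intersection of one or more mirrors. Let $\tilde X\to X$ be obtained by blowing up the strict transforms of all flats, in order of increasing dimension. Lemma \ref{lem:flats} shows that the flats intersect cleanly and that the construction commutes with passing to fibers. It is the maximal wonderful model of the arrangement, and has the following standard properties \cite{Li}.
\begin{itemize}
\item $\tilde X$ is smooth over $R$, and $\tilde X\ssm X^\circ$ is a relative simple normal crossing divisor with one component $D_Z$ for each flat $Z$.
\item The total transform of a mirror $H$ is $\sum_{Z\subset H}D_Z$.
\item $D_Z$ and $D_{Z'}$ meet only if one of $Z,Z'$ contains the other. If $Z'\subset Z$, then $D_Z\cap D_{Z'}$ is irreducible and maps onto $Z'$.
\end{itemize}

\subsection{Tame covers and meridians}\label{ss:tame}
We call a finite \'etale cover of $X^\circ_k$ \emph{tame} if it is tamely ramified along the special fibers of all the $D_Z$. A cover of $\M^\circ_k$ is tame if its pullback to $X_k^\circ$ is. By Abhyankar's lemma \cite[XIII, \S5]{SGA1}, the special fiber of any finite \'etale cover of $X^\circ$ is tame.

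Let $x\in X(k)$ lie on exactly one mirror $H$. Such points exist, by Lemma \ref{lem:flats} and the finiteness of the set of cusps. The triflection in $H$ defines an element $\tau\in\Lambda$ of order $3$ that fixes $H$ pointwise. Let $U$ be the strict localization of $X$ at $x$. As $3$ is invertible, $U/\la\tau\ra$ is regular and contains $H$ as a smooth relative divisor. By Abhyankar's lemma again, the fundamental group of $(U\ssm H)/\la\tau\ra$ is procyclic, it is generated by the image of a meridian of the complex fiber, and it equals the tame fundamental group of the special fiber. A \emph{meridian} of $\M^\circ_k$ is the image in $\pi_1^{\mathrm{tame}}(\M^\circ_k)$ of a topological generator of such a group. So the squares of the meridians of the two geometric fibers generate the same closed normal subgroup of $\pi_1(\M^\circ_R)$.

\subsection{A hyperplane section}
We get rid of the cusps by cutting with a generic hyperplane. Choose a base point $o\in X^\circ(R)$. After composing with a Veronese map, we may assume that projection from $o$ embeds $X\ssm o$. Consider the projective space over $R$ of hyperplanes through $o$, and its local ring at the generic point of the special fiber. Let $R_1$ be the completed strict henselization of this ring. It is a discrete valuation ring with uniformizer $p$. Write $k_1$ and $K_1$ for its residue field and fraction field. Since $k$ is countable, we may identify an algebraic closure of $K_1$ with $\CC$, as an $\Oc$-algebra.

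Let $T\subset X_{R_1}$ be the tautological hyperplane section. It misses the cusps and the flats of dimension zero. By Bertini's theorem it is smooth and projective over $R_1$, of dimension $12$, and transversal to all flats. So the mirrors induce an arrangement on $T$, whose wonderful model $\tilde T$ is the preimage of $T$ in $\tilde X_{R_1}$. We use the terminology and notation of Subsection \ref{ss:flats} for $T$ as well.

\begin{proposition}\label{prop:section}\leavevmode
\begin{enumerate}
\item[(a)] The map $\pi_1(T^\circ_\CC)\to\pi_1(X^\circ_\CC)$ is an isomorphism, and $T_{k_1}$ and $X_k$ are irreducible.
\item[(b)] A finite \'etale cover of $X^\circ_K$ extends to one of $X^\circ$ if its pullback to $T^\circ_{K_1}$ is unramified at the generic point of $T_{k_1}$.
\item[(c)] The map $\pi_1(X^\circ_\CC)\to\pi_1(X^\circ)$ is onto, and $\pi_1^{\mathrm{tame}}(X^\circ_k)\to\pi_1(X^\circ)$ is an isomorphism.
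\end{enumerate}
\end{proposition}
\begin{proof}
(a) The flats and the cusps define a Whitney stratification of the closure of $X_\CC$, and our hyperplane is transversal to it. By the Lefschetz theorem for smooth quasi-projective varieties \cite[II.1.2]{GM}, $T^\circ_\CC$ is connected and has the same fundamental group as $X^\circ_\CC$. As $T$ is smooth and proper, its special fiber is then irreducible. The generic hyperplane meets every component of $X_k$, so $X_k$ is irreducible too.

(b) The universal hyperplane section is a projective bundle over $X\ssm o$. So the local rings of $X$ and $T$ at the generic points of their special fibers form an extension of discrete valuation rings with ramification index one and separable residue extension. Normalization commutes with such an extension. Hence the cover is unramified at the generic point of $X_k$, and it extends by purity of the branch locus.

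(c) Write $\pi$ for the profinite group in (a). A connected finite \'etale cover of $X^\circ$ has an $R$-point over $o$, so its generic fiber is geometrically connected. This says that $\pi\to\pi_1(X^\circ)$ is onto. It follows that $\gamma:\pi_1(T^\circ)\to\pi_1(X^\circ)$ is onto.

We claim that $\gamma$ is injective. The base point gives decompositions
\[
\pi_1(T^\circ_{K_1})=\pi\rtimes\Gal_{K_1},\qquad \pi_1(X^\circ_K)=\pi\rtimes\Gal_K .
\]
Here $\Gal_{K_1}$ acts on $\pi$ through $\Gal_K$. It maps onto $\Gal_K$, because every finite extension of $K$ is defined by an Eisenstein polynomial, which stays irreducible over $K_1$. Let $f$ be a homomorphism from $\pi_1(T^\circ)$ to a finite group. It kills $\Gal_{K_1}$, since $R_1$ is strictly henselian. So $f|_\pi$ is invariant under $\Gal_K$, and extends to a homomorphism on $\pi_1(X^\circ_K)$ that kills $\Gal_K$. By (b) this extension factors through $\pi_1(X^\circ)$. Thus $f$ factors through $\gamma$, which proves the claim.

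Now $T^\circ$ is the complement of a relative normal crossing divisor in the smooth proper scheme $\tilde T$. Hence $\pi_1^{\mathrm{tame}}(T^\circ_{k_1})\cong\pi_1(T^\circ)$ \cite[Appendix]{LO}. So the composite
\[
\pi_1^{\mathrm{tame}}(T^\circ_{k_1})\longrightarrow\pi_1^{\mathrm{tame}}(X^\circ_k)\longrightarrow\pi_1(X^\circ)
\]
is an isomorphism. The first arrow is onto by Bertini's irreducibility theorem. Therefore the second is an isomorphism.
\end{proof}

\subsection{Ample boundaries}
A \emph{stratum} of $\tilde T$ is a connected component of an intersection of divisors $D_Z$, where we allow $\tilde T$ itself. Its \emph{boundary} is the union of the strata properly contained in it.

\begin{proposition}\label{prop:ample}
Every stratum $Q$ of $\tilde T$ carries a relatively ample effective divisor supported on its boundary.
\end{proposition}
\begin{proof}
We work with rational divisor classes. Over $\CC$, the Hodge class is a positive multiple of the class of the tautological line bundle on $\BB$. The normal bundle of a mirror is the dual of the tautological bundle. Moreover the sum of the mirrors is the divisor of an automorphic form of positive weight, obtained from Borcherds' form $\Phi_{12}$ \cite[Thm.~7.1]{A00}. So $T$ has a relatively ample class $\ell$ with
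\begin{equation}\label{eq:classes}
\textstyle\sum_H H=c\,\ell\quad(c>0),\qquad H|_H=-\ell|_H\ \text{ for every mirror $H$}.
\end{equation}
These identities hold over $R_1$, because the Picard group of a smooth projective $R_1$-scheme injects into that of its complex fiber.

Let $n$ be the number of mirrors. Choose rational numbers $0<\eps_1\ll\eps_2\ll\dots\ll\eps_{12}\ll1$ and put $\eps_Z=\eps_{\codim Z}$. By the construction of $\tilde T$ as an iterated blowup, we can arrange that
\[
\alpha=\ell-\textstyle\sum_Z\eps_ZD_Z
\]
is relatively ample, that $\eps_r>n\eps_{r-1}$ for all $r>1$, and that $\eps_{12}<1/(c+n)$.

Let $Q$ be a component of $D_{Z_1}\cap\dots\cap D_{Z_m}$, where $T=Z_0\supsetneq Z_1\supsetneq\dots\supsetneq Z_m$. Put $e_0=0$ and $e_i=\eps_{Z_i}$. For $1\le i\le m$, let $h_i$ be the average of the total transforms of the mirrors that contain $Z_i$ but not $Z_{i-1}$. Let $h_\infty$ be the sum of the total transforms of the mirrors not containing $Z_m$, divided by $c+n'$, where $n'$ is the number of mirrors that do contain $Z_m$. By \eqref{eq:classes}, the class of $h_i$ on $Q$ is $-\ell$ and that of $h_\infty$ is $\ell$. So the divisor
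\[
(1+e_m)h_\infty+\sum_{i=1}^m(e_i-e_{i-1})h_i-\sum_Z\eps_ZD_Z
\]
has the same class on $Q$ as $\alpha$. If $D_Z$ meets $Q$, then $Z$ is comparable with every $Z_i$, and the coefficient of $D_Z$ in this divisor is as follows.
\begin{itemize}
\item If $Z=Z_j$, it is $\sum_{i\le j}(e_i-e_{i-1})-e_j=0$.
\item If $Z_i\subsetneq Z\subsetneq Z_{i-1}$, it is at least $e_{i-1}+(e_i-e_{i-1})/n-\eps_Z$, which is positive because $e_i>n\eps_Z$.
\item If $Z\subsetneq Z_m$, it is at least $1/(c+n)-\eps_Z>0$.
\end{itemize}
So a positive multiple of this divisor restricts to $Q$ as required.
\end{proof}

\section{Local monodromy groups and their centralizers}\label{s:local}

In this section we work over $\CC$, and we name groups and conjugacy classes as in \cite{Atlas}.

\subsection{The local groups}\label{ss:local}
Let $t\in\Bi$ be the involution that exchanges the two factors. The involutions outside $\Mon\times\Mon$ are the elements $t_a=(a,a^{-1})t$ with $a\in\Mon$. They are all conjugate, they generate $\Bi$, and
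\[
t_at_b=(ab^{-1},a^{-1}b).
\]
The centralizer of $t$ is the product of $\la t\ra$ and the diagonal copy of $\Mon$.

Let $x\in\BB$, and let $L_{m_1}\perp\dots\perp L_{m_s}$ be the lattice spanned by its roots. Put
\[
W_x=\Sym_{m_1+1}\times\dots\times\Sym_{m_s+1}\qquad(1\le m_i\le4).
\]
We regard $W_x$ as a reflection group of rank $\sum m_i$, whose reflections are the transpositions in the factors. Let $U_x$ be a small ball about $x$ and $G_x$ the group generated by the triflections fixing $x$. By a theorem of Orlik and Solomon \cite{OS}, the reflection groups $G_x$ and $W_x$ have isomorphic orbit spaces and discriminants (see \cite[\S3, (6)]{A09a}). So $\pi_1(U_x^\circ/G_x)$ is a product of braid groups whose standard generators are meridians. The monodromy of the bimonster cover on this group therefore factors through a homomorphism
\[
\varphi_x:W_x\to\Bi .
\]
The subgroup $\pi_1(U_x^\circ)$ contains the cubes of the meridians, so it still maps onto $W_x$.

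\begin{lemma}\label{lem:pairs}
Two distinct reflections of $W_x$ are mapped by $\varphi_x$ to involutions $t_a,t_b$. The element $ab^{-1}$ lies in the class $2A$ if the reflections commute, and in the class $3A$ otherwise. In particular $\varphi_x$ is injective on the set of reflections.
\end{lemma}
\begin{proof}
The two reflections generate a parabolic subgroup, which is $W_{x'}$ for a point $x'$ near $x$. The root lattice of $x'$ is $L_1\perp L_1$ or $L_2$. Neither has a proper overlattice with inner products in $\theta\E$, so it is primitive in $L$. The primitive copies of either lattice form a single $\PU(L)$-orbit \cite[Thm.~2.8]{EL}. So it suffices to prove the lemma for one point with root lattice $L_4$.

By \cite{AB}, the isomorphism \eqref{eq:EL} takes $26$ distinguished meridians to the $26$ nodes that generate the bimonster. Four of these meridians, forming a path, generate the local braid group along a $9$-ball with root lattice $L_4$. For the nodes the assertion is well known \cite{CNS}. It can be read off from the diagram $Y_{555}$, in which two adjacent nodes commute with $Y_{552}\cong3{\cdot}\Fi_{24}$, and two nonadjacent nodes commute with $Y_{533}$, which involves the Baby Monster.
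\end{proof}

\subsection{Centralizers}
The group theory behind the main theorem is the following statement.

\begin{proposition}\label{prop:centralizer}
If $W_x$ has rank at least $10$, then no element of $\Bi$ of prime order $\ge5$ centralizes $\varphi_x(W_x)$.
\end{proposition}

We first collect the known facts that enter its proof.
\begin{enumerate}
\item[(F1)] The centralizer of an element of $\Mon$ of prime order $\ge5$ contains no elementary abelian group of order $2^7$.
\item[(F2)] $\Mon$ has no subgroup of order $8$ whose nontrivial elements all lie in $2A$.
\item[(F3)] For $a\in3A$, the normalizer of $\la a\ra$ in $\Mon$ is $3{\cdot}\Fi_{24}$. The $2A$-elements that invert $a$ map to $3$-transpositions of $\Fi_{24}$.
\item[(F4)] Four distinct commuting $3$-transpositions of $\Fi_{24}$ generate a group of order $16$.
\item[(F5)] If an element of $\Fi_{24}$ has prime order $\ge5$ and the order of its centralizer is divisible by $16$, then that centralizer is $5\times\Sym_9$ or $7\times\Sym_7$.
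\end{enumerate}
The last three are in \cite{Atlas}. For (F4), recall that the relations within a maximal commuting set of $3$-transpositions are the words of the Golay code. For (F5), the centralizers in $\Fi_{24}'$ of the relevant classes other than $5A$ and $7A$ have orders $2058,132,234,17,23,29$.

As to (F1), the only such centralizers of order divisible by $2^7$ are $5\times\mathrm{HN}$, $7\times\mathrm{He}$ and $5^{1+6}{:}2J_2$ \cite{Atlas}. The $2$-ranks of $\mathrm{HN}$, $\mathrm{He}$ and $J_2$ are $6$, $6$ and $4$ \cite[Table 5.6.1]{GLS}.

We recall the proof of (F2). Each $u\in2A$ has its own axis $e_u$ in the Griess algebra, and $e_ue_v=\frac18(e_u+e_v-e_{uv})$ when $u,v,uv\in2A$. The product of two $\frac14$-eigenvectors of $e_u$ lies in the sum of its eigenspaces for $0$ and $1$ \cite[Ch.~8]{Iv}. Suppose that $u,v,w$ generate a group as in (F2), and put $d_y=e_y-e_{uy}$. Then $d_v$, $d_w$ and $d_{vw}$ are nonzero $\frac14$-eigenvectors of $e_u$, and $d_vd_w=-\frac14d_{vw}$. This is a contradiction.

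\begin{proof}[Proof of Proposition \ref{prop:centralizer}]
Suppose that there is such an element. After a conjugation, any chosen reflection maps to $t=t_1$. The element then has the form $(h,h)$, and $h$ commutes with $a$ whenever $t_a\in\varphi_x(W_x)$.

\smallskip
\emph{Case 1: all $m_i$ equal $1$.} Take ten reflections. The relations among their images form a binary code of length $10$, in which all weights are even. By Lemma \ref{lem:pairs} there is no word of weight $2$. Suppose there is one of weight $4$. After a conjugation it reads $t_1t_at_bt_c=1$, so that $\{1,a,b,c\}$ is a group. If $t_d$ is the image of a fifth reflection, then $a,b,c,d,da,db,dc$ all lie in $2A$, contrary to (F2).

So all nonzero weights are at least $6$. The code then has dimension at most $2$, because the seven nonzero words of a subcode of dimension $3$ would have total weight at most $4\cdot10<7\cdot6$. The even products of our ten involutions therefore form an elementary abelian group of order at least $2^7$. It lies in the diagonal copy of $\Mon$ and commutes with $h$, contrary to (F1).

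\smallskip
\emph{Case 2: the largest $m_i$, say $m_1$, is at least $2$.} Choose two noncommuting reflections in the first factor. We may assume that they map to $t_1$ and $t_a$, with $a\in3A$. The reflections that commute with both generate
\[
W'=\Sym_{m_1-2}\times\Sym_{m_2+1}\times\dots\times\Sym_{m_s+1}.
\]
For each of $m_1=2,3,4$, the group $W'$ has rank at least $7$ and at least three nontrivial factors. So it has four commuting reflections, and its nontrivial factors permute at least $7+3=10$ letters in total.

A reflection of $W'$ maps to some $t_b$ with $b,ba^{-1}\in2A$. Then $b$ inverts $a$. By (F3), sending the reflection to $b$ modulo $\la a\ra$ defines a homomorphism $\psi:W'\to\Fi_{24}$ that takes reflections to $3$-transpositions.

Distinct reflections have distinct images under $\psi$. Otherwise $bb'\in\la a\ra$ for two of them. By Lemma \ref{lem:pairs} they would lie in the same factor of $W'$, with $bb'=a^{\pm1}$. A reflection from another factor would then give an element $b''$ that both centralizes and inverts $a$.

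The image $\bar h$ of $h$ in $\Fi_{24}$ has prime order $\ge5$ and centralizes $\psi(W')$. By (F4) and (F5), $\psi(W')$ lies in a subgroup $\Sym_9$ or $\Sym_7$. The $3$-transpositions of $\Fi_{24}$ in this subgroup are odd involutions, since they lie outside $\Fi_{24}'$. They do not have cycle type $2^3$, because two involutions of that type can have a product of order $7$. So they are ordinary transpositions. As $\psi$ is injective on reflections, the nontrivial factors $\Sym_j$ of $W'$ then act on disjoint sets of $j$ letters each. This needs at least $10$ letters, and there are at most $9$.
\end{proof}

\begin{remark}
The bound $10$ is sharp. For the root lattice $L_4\perp L_4\perp L_1$ of rank $9$, the local group lies in the subgroup $\Sym_5\times\Sym_{12}$ of $\Bi$ as $\Sym_5\times(\Sym_5\times\Sym_2)$, and it commutes with a further $\Sym_5$.
\end{remark}

\section{Reduction of the bimonster cover}\label{s:proof}

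\subsection{The model over the Eisenstein field}\label{ss:model}
Put $F=\QQ(\omega)$. The Monster is simple and has no outer automorphisms, so $\Bi$ has trivial center and $\Aut(\Bi)=\Bi$. The kernel of $\pi_1(\M^\circ_{\bar F})\to\Bi$ is generated by the squares of the elements of the inertia groups along the discriminant. It is therefore normal in $\pi_1(\M^\circ_F)$. Conjugation now defines a homomorphism
\[
\pi_1(\M^\circ_F)\to\Aut(\Bi)=\Bi
\]
that extends the given one, and it is the only extension. So the bimonster cover has a unique model $\Y_F$ as a $\Bi$-torsor over $\M^\circ_F$.

Let $Y$ be the pullback of $\Y_F$ to $X^\circ_K$. Its geometric monodromy group is normal in $\Bi$ and contains the cubes of the meridians, so it is all of $\Bi$. By Proposition \ref{prop:section}(a) the same holds on $T^\circ_\CC$.

\begin{lemma}\label{lem:order2}
The local monodromy of $Y_\CC$ around every divisor $D_Z$ has order at most $2$.
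\end{lemma}
\begin{proof}
Let $x\in\BB$ lie over a general point of $Z$. A loop around $D_Z$ is an orbit of the circle of scalars acting in the directions normal to $Z$, so it is central in $\pi_1(U_x^\circ)$. Its image in $W_x$ is then central, and the center of $W_x$ is killed by $2$.
\end{proof}

\subsection{Monodromy on the boundary surfaces}
We remove the ramification by Kawamata's covering trick \cite[Thm.~17]{Kaw}, which works over $R_1$ as follows. Take a sufficiently ample line bundle $N$ on $\tilde T$. For each flat $Z$ choose twelve divisors $C_{Z,j}\in|2N-D_Z|$, such that all these divisors together with all the $D_Z$ have relative simple normal crossings. This is possible by Bertini's theorem over the infinite field $k_1$. Let
\[
\kappa:V\to\tilde T
\]
be the normalization in the compositum of the double covers branched along the divisors $D_Z+C_{Z,j}$.

At any point of $D_Z$, at least one of the $C_{Z,j}$ is absent. So \'etale locally $\kappa$ extracts the square roots of the equations of all the branch divisors through the point. Hence $V$ is smooth and projective over $R_1$, the map $\kappa$ is \'etale at the generic point of the special fiber, and $\kappa^*D_Z=2D'_Z$ for a relative simple normal crossing divisor $\sum D'_Z$. We stratify $V$ by the $D'_Z$. Each stratum of $V$ is finite over a stratum of $\tilde T$, so Proposition \ref{prop:ample} holds for $V$ as well. By Lemma \ref{lem:order2}, the pullback of $Y$ extends to an \'etale $\Bi$-torsor $Y'$ on all of $V_{K_1}$.

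\begin{proposition}\label{prop:surfaces}
On every two-dimensional stratum $Q$ of $V_\CC$, the monodromy group of $Y'_\CC$ has order $2^a3^b$ for some $a,b$.
\end{proposition}
\begin{proof}
We work over $\CC$. The stratum $Q$ is a component of $D'_{Z_1}\cap\dots\cap D'_{Z_{10}}$ for a chain $Z_1\supsetneq\dots\supsetneq Z_{10}$ of flats of $T$. Their codimensions satisfy $0=r_0<r_1<\dots<r_{10}\le12$. Consequently
\begin{equation}\label{eq:jumps}
r_{10}\ge10,\qquad r_i-r_{i-1}\le3\quad\text{for all $i$}.
\end{equation}
Let $\hat Q$ be a connected component of the preimage of $Q$ in $Y'$. The monodromy group is its stabilizer $G\subset\Bi$. Let $\hat D_i$ be the connected component of the preimage of $D'_{Z_i}$ that contains $\hat Q$. It is smooth and invariant under $G$.

Let $\bar Y$ be the normalization of $X_\CC$ in $Y_\CC$, and let $\hat Z_i$ be the image of $\hat D_i$ under the equivariant map $Y'\to\bar Y$. It is irreducible, closed and invariant under $G$, and it maps finitely onto $Z_i$. We have $\hat Z_{i+1}\subset\hat Z_i$. Indeed, the component of $\hat D_i\cap\hat D_{i+1}$ through $\hat Q$ maps onto $D_{Z_i}\cap D_{Z_{i+1}}$, hence onto $Z_{i+1}$, and so its image in $\bar Y$ is all of $\hat Z_{i+1}$.

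Let $\Sigma_i$ be the set of involutions of $\Bi$ that fix pointwise some irreducible divisor of $\bar Y$ containing $\hat Z_i$. Then $\Sigma_1\subset\dots\subset\Sigma_{10}$, and $G$ normalizes each of these sets. By Subsection \ref{ss:local}, applied near a general point of $\hat Z_i$, the set $\Sigma_i$ is the image of the set of reflections of a local group of rank $r_i$. By Lemma \ref{lem:pairs} it is a bijective image, and the bijection respects conjugation.

In this way identify $\Sigma_{10}$ with the set of reflections of $W=W_x$, where $x$ lies over a general point of $Z_{10}$. The subset $\Sigma_i$ is closed under conjugation by its own elements, so it is the set of reflections of a parabolic subgroup $W_i\subset W$. The type of a product of symmetric groups can be read off from the way its reflections conjugate one another. So $W_i$ has rank $r_i$. Put $W_0=1$.

Let $g\in G$ have prime order $q\ge5$. Its action on $\Sigma_{10}$ preserves the Coxeter relations, so it defines an automorphism of $W$ that preserves every $W_i$. Suppose that it moves a factor of $W$. Then it permutes $q$ factors cyclically. The first $W_i$ that meets one of them nontrivially meets all of them, and so $r_i-r_{i-1}\ge q$, contrary to \eqref{eq:jumps}.

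So $g$ preserves each factor. If it acts nontrivially on one, then that factor is $\Sym_5$ and $g$ acts on it by conjugation with a $5$-cycle. The only parabolic subgroups of $\Sym_5$ normalized by a $5$-cycle are $1$ and $\Sym_5$. So $r_i-r_{i-1}\ge4$ for some $i$, again contrary to \eqref{eq:jumps}.

Thus $g$ centralizes $\Sigma_{10}$, which generates $\varphi_x(W_x)$. This contradicts Proposition \ref{prop:centralizer}.
\end{proof}

\subsection{Proof of the main theorem}
\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
By Propositions \ref{prop:ample} and \ref{prop:surfaces}, Theorem \ref{thm:criterion} of the Appendix applies to $V$ and $Y'_\CC$. It yields an \'etale $\Bi$-torsor $Y''$ on $V$ and an isomorphism $Y''_\CC\cong Y'_\CC$.

The Galois group of $\kappa$ is a $2$-group, so the monodromy group of $Y'_\CC$ contains $\Mon\times\Mon$. This subgroup has trivial centralizer in $\Bi$, so the torsor $Y'_\CC$ has no nontrivial automorphism. The isomorphism is therefore unique, and hence defined over $K_1$. So $Y'$ is unramified at the generic point of $V_{k_1}$. Since $\kappa$ is \'etale there, the pullback of $Y$ to $T^\circ_{K_1}$ is unramified at the generic point of $T_{k_1}$. By Proposition \ref{prop:section}(b), $Y$ extends to an \'etale cover of $X^\circ$.

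This holds for every maximal ideal of $\Oc$ and every component $X$. So the normalization of $S^\circ$ in the pullback of $\Y_F$ is \'etale over $S^\circ$. The actions of $\Bi$ and $\Lambda$ extend to it, and so it descends to a $\Bi$-torsor $\Y$ on $\M^\circ$. Uniqueness follows from Subsection \ref{ss:model} and the normality of $\M^\circ$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
In characteristic zero this is \eqref{eq:EL}. In characteristic $p$, any finite cover is defined over a countable algebraically closed subfield, so we may take $k$ as in Section \ref{s:moduli}. Covers of $\M^\circ$ are $\Lambda$-equivariant covers of $S^\circ$. So by Proposition \ref{prop:section} the stack $\M^\circ_k$ is connected, and we have maps
\[
\pi_1(\M^\circ_\CC)\twoheadrightarrow\pi_1(\M^\circ_R)\xleftarrow{\ \cong\ }\pi_1^{\mathrm{tame}}(\M^\circ_k).
\]
Let $\Pi$ be the quotient of the last group by the closed normal subgroup generated by the squares of the meridians. By Subsection \ref{ss:tame} and \eqref{eq:EL}, these maps induce a surjection $\Bi\to\Pi$. The monodromy of $\Y_R$ gives a homomorphism $\Pi\to\Bi$, and the composite $\Bi\to\Pi\to\Bi$ is the identity. So both maps are isomorphisms.
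\end{proof}

\subsection{Galois representations}
\begin{proof}[Proof of Corollary \ref{cor:galois}]
(i) Over the completed strict henselization of the local ring at $v$, the $3$-torsion of $A$ is constant. So for a suitable level structure $A$ defines a point of $X$ with values in that ring. If the reduction has no root, this point lies in $X^\circ$, over which $\Y$ is \'etale.

In general, lift the point to $\tilde X$, and consider the strict localization of $\tilde X$ at its reduction. By Abhyankar's lemma, the monodromy group of $\Y$ on the complement of the boundary in this local scheme is abelian and generated by the inertia groups of the $D_Z$. By Lemma \ref{lem:order2} it is killed by $2$. The inertia group at $v$ maps into it. Since $v$ is odd, the image is a tame quotient, and hence cyclic.

(ii) By Proposition \ref{prop:section}(c), the monodromy group of $\Y$ on $X^\circ_k$ is all of $\Bi$. Apply Chebotarev's theorem to a model of $X^\circ_k$ over a finite field.
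\end{proof}

\section{Appendix: a criterion for good reduction}

Let $R$ be any complete discrete valuation ring with separably closed residue field of characteristic $p>0$ and with fraction field $K$ of characteristic zero. Let $G$ be a finite group and $Q$ a smooth projective $R$-scheme. We say that an \'etale $G$-torsor on $Q_{\bar K}$ has \emph{good reduction} if it is the pullback of an \'etale $G$-torsor on $Q$. We use four theorems of Grothendieck.
\begin{enumerate}
\item[(G1)] For $Q$ smooth and proper over $R$, the pullback of finite \'etale covers from $Q$ to $Q_{\bar K}$ is fully faithful. A torsor whose monodromy group has order prime to $p$ has good reduction \cite[X, \S\S2--3]{SGA1}.
\item[(G2)] A proper $R$-scheme has the same finite \'etale covers as its special fiber \cite[X, 2.1]{SGA1}.
\item[(G3)] Finite \'etale covers descend along finite surjective morphisms \cite[IX, 4.7]{SGA1}.
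\item[(G4)] A smooth projective variety of dimension at least $3$ has the same finite \'etale covers as the support of any ample effective divisor on it \cite[XII, 3.5]{SGA2}.
\end{enumerate}

Let $V$ be a smooth projective $R$-scheme of pure dimension at least $2$, with a relative simple normal crossing divisor $\sum D_i$. Its \emph{strata} are the connected components of the intersections of the $D_i$, including the components of $V$ itself. The \emph{boundary} of a stratum is the union of the strata properly contained in it.

\begin{theorem}\label{thm:criterion}
Suppose that every stratum of dimension at least $3$ carries a relatively ample effective divisor supported on its boundary. Then an \'etale $G$-torsor $Y$ on $V_{\bar K}$ has good reduction if and only if its restriction to every two-dimensional stratum does. In particular, $Y$ has good reduction if its monodromy group on every two-dimensional stratum has order prime to $p$.
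\end{theorem}
\begin{proof}
The condition is clearly necessary, and the last assertion follows from the first by (G1). For sufficiency we show, by induction on the dimension, that $Y$ has good reduction on every stratum $Q$ of dimension at least $3$.

Let $C$ be the support of a divisor on $Q$ as in the hypothesis. Its irreducible components $C_j$ are strata of dimension $\dim Q-1$. By induction, each carries a torsor $Y_j$ whose geometric generic fiber is identified with the restriction of $Y$. The double and triple intersections of the $C_j$ are smooth and proper over $R$. So by (G1) the identity of $Y$ extends uniquely to isomorphisms $Y_i\cong Y_j$ over $C_i\cap C_j$, and these satisfy the cocycle condition. By (G3), applied to $\coprod C_j\to C$, the $Y_j$ glue to a torsor $Y_C$ on $C$ whose pullback to $C_{\bar K}$ is the restriction of $Y$.

By (G4) the special fiber of $Y_C$ extends to the special fiber of $Q$. By (G2), applied to both $Q$ and $C$, this extension lifts to a torsor $Y_Q$ on $Q$ that restricts to $Y_C$. The torsors $(Y_Q)_{\bar K}$ and $Y|_{Q_{\bar K}}$ are isomorphic on $C_{\bar K}$. By (G4), now applied over $\bar K$, they are isomorphic on $Q_{\bar K}$.
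\end{proof}

\begin{thebibliography}{SGA2}

\bibitem[Ach]{Ach} J.~Achter, \emph{Arithmetic occult period maps}, Algebr. Geom. 7 (2020).

\bibitem[A00]{A00} D.~Allcock, \emph{The Leech lattice and complex hyperbolic reflections}, Invent. Math. 140 (2000).

\bibitem[A09a]{A09a} D.~Allcock, \emph{A monstrous proposal}, in: Groups and Symmetries, CRM Proc. Lecture Notes 47 (2009); arXiv:math/0606043.

\bibitem[A09b]{A09b} D.~Allcock, \emph{On the $Y_{555}$ complex reflection group}, J. Algebra 322 (2009).

\bibitem[AB]{AB} D.~Allcock and T.~Basak, \emph{The Deligne--Mostow $9$-ball, and the monster}, arXiv:2309.00148.

\bibitem[ABL]{ABL} D.~Allcock, T.~Basak and E.~Looijenga, \emph{The moduli space of cubic surfaces and its orbifold fundamental group}, arXiv:2610.16080.

\bibitem[Atlas]{Atlas} J.~Conway, R.~Curtis, S.~Norton, R.~Parker and R.~Wilson, \emph{Atlas of Finite Groups}, Oxford Univ. Press, 1985.

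\bibitem[CNS]{CNS} J.~Conway, S.~Norton and L.~Soicher, \emph{The Bimonster, the group $Y_{555}$, and the projective plane of order $3$}, in: Computers in Algebra, Dekker, 1988.

\bibitem[EL]{EL} P.~Engel and E.~Looijenga, \emph{Allcock's monstrous proposal}, arXiv:2612.48418.

\bibitem[GLS]{GLS} D.~Gorenstein, R.~Lyons and R.~Solomon, \emph{The Classification of the Finite Simple Groups, Number 3}, Amer. Math. Soc., 1998.

\bibitem[GM]{GM} M.~Goresky and R.~MacPherson, \emph{Stratified Morse Theory}, Springer, 1988.

\bibitem[Iv]{Iv} A.~A.~Ivanov, \emph{The Monster Group and Majorana Involutions}, Cambridge Univ. Press, 2009.

\bibitem[Kaw]{Kaw} Y.~Kawamata, \emph{Characterization of abelian varieties}, Compositio Math. 43 (1981).

\bibitem[KR]{KR} S.~Kudla and M.~Rapoport, \emph{Special cycles on unitary Shimura varieties II: global theory}, J. Reine Angew. Math. 697 (2014).

\bibitem[Lan]{Lan} K.-W.~Lan, \emph{Arithmetic Compactifications of PEL-type Shimura Varieties}, Princeton Univ. Press, 2013.

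\bibitem[Li]{Li} L.~Li, \emph{Wonderful compactification of an arrangement of subvarieties}, Michigan Math. J. 58 (2009).

\bibitem[LO]{LO} M.~Lieblich and M.~Olsson, \emph{Generators and relations for the \'etale fundamental group}, Pure Appl. Math. Q. 6 (2010).

\bibitem[Loo]{Loo} E.~Looijenga, \emph{Cubic threefolds moduli and the Monster group}, arXiv:2310.20124.

\bibitem[Ob]{Ob} A.~Obus, \emph{Good reduction of three-point Galois covers}, arXiv:1208.3909.

\bibitem[OS]{OS} P.~Orlik and L.~Solomon, \emph{Discriminants in the invariant theory of reflection groups}, Nagoya Math. J. 109 (1988).

\bibitem[Ray]{Ray} M.~Raynaud, \emph{Sp\'ecialisation des rev\^etements en caract\'eristique $p>0$}, Ann. Sci. \'Ecole Norm. Sup. 32 (1999).

\bibitem[SGA1]{SGA1} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem[SGA2]{SGA2} A.~Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland, 1968.

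\end{thebibliography}
\end{document}
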